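\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\Iex}{I_{\mathrm{ex}}}
\newcommand{\Idis}{I_{\mathrm{dis}}}
\DeclareMathOperator{\oa}{oa}
\DeclareMathOperator{\pre}{pre}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Pre}{Pre}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
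\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[Anomalous subvarieties for split rational maps]{Anomalous Subvarieties for Arbitrary Split Rational Maps: Uniform Structure and Bounded Height Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi=f_1\times\ldots\times f_n$ act on $(\bP^1)^n$, where the $f_i\in\Qbar(x)$ have degree at least $2$, and let $X$ be an irreducible subvariety of dimension $r$. When the $f_i$ are disintegrated polynomials, Ghioca and Nguyen showed that the anomalous locus of $X$ is closed, and that away from it $X$ meets the periodic subvarieties of codimension $r$ in a set of bounded height. We prove both statements for all $\varphi$: the $f_i$ may be any mixture of disintegrated rational functions, power maps, Chebyshev polynomials and Latt\`es maps. Both results are uniform in $X$, and the height bound is $c\,(1+h(X))$ with $c$ depending only on $\varphi$ and $\deg X$. This answers the periodic part of a question of Ghioca and Nguyen. For preperiodic subvarieties we obtain the same bound for points in a fixed $p$-adic field of good reduction, and hence the finiteness of the non-anomalous intersection points of bounded degree.
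\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Unless stated otherwise, varieties are defined over $\Qbar\subset\C$ and are identified with their $\Qbar$-points, and subvarieties are closed. We write $f^k$ for the $k$-th iterate of a map $f$, $h$ for the absolute logarithmic Weil height, and $h_n$ for the sum of the heights of the coordinates on $(\bP^1)^n$. For an irreducible $X\subseteq(\bP^1)^n$, we let $\deg X$ be its degree and $h(X)$ the height of its Chow form in the Segre embedding.

Let $X$ be an irreducible subvariety of an $n$-dimensional variety in which certain subvarieties have been declared special. An irreducible $Y\subseteq X$ is \emph{anomalous} if
\begin{equation}\label{eq:anomalous}
Y\subseteq Z\quad\text{and}\quad \dim Y>\max\{0,\dim X+\dim Z-n\}
\end{equation}
for some special $Z$. What remains of $X$ after removing all such $Y$ is denoted $X^{\oa}$. In $\Gm^n$ the special subvarieties are the cosets of subtori. There Bombieri, Masser and Zannier \cite{BMZ07} proved that $X^{\oa}$ is open, and Habegger \cite{Hab09a} proved that it meets the algebraic subgroups of codimension $\dim X$ in a set of bounded height. The latter theorem has been made explicit \cite{Hab12}, and extended to abelian varieties \cite{Hab09b}, semiabelian varieties \cite{Kuh20} and abelian schemes \cite{Ge}.

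Now let $f_1,\ldots,f_n\in\Qbar(x)$ have degree at least $2$, and let $\varphi=f_1\times\ldots\times f_n$. A rational function is \emph{exceptional} if it is a Latt\`es map or is conjugate to $x^{\pm d}$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. Otherwise it is \emph{disintegrated}. Let $\Per^{[r]}$ (resp.\ $\Pre^{[r]}$) be the union of the irreducible $\varphi$-periodic (resp.\ $\varphi$-preperiodic) subvarieties of codimension $r$. Taking as special the products of a point and a periodic subvariety, Ghioca and Nguyen proved the following, after Nguyen \cite{Ngu15} had treated curves.

\begin{theorem}[{\cite[Theorems 1.3 and 1.4]{GN}}]\label{thm:GN}
If every $f_i$ is a disintegrated polynomial and $X\subseteq(\bP^1)^n$ is irreducible of dimension $r$, then $X^{\oa}$ is open in $X$ and $X^{\oa}\cap\Per^{[r]}$ has bounded height.
\end{theorem}

They asked whether this holds for disintegrated rational functions \cite[Question 7.3(a)]{GN}, and observed that it would if the Medvedev--Scanlon classification of periodic subvarieties \cite{MS2014} carried over from polynomials. They also asked for a version with preperiodic subvarieties \cite[Questions 1.6 and 7.3(b)]{GN}. A further case is covered neither by Theorem~\ref{thm:GN} nor by the theorems on algebraic groups, namely that in which only some of the $f_i$ are exceptional. One cannot treat the two kinds of coordinates separately, since $X$ may dominate both factors.

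We remove all hypotheses on the $f_i$. For this, cosets must be counted as special. Indeed, if $f_1=f_2=x^{\pm2}$, then the line $x_2=2x_1$ meets the periodic curve $x_2^k=x_1^{k+1}$ at $(2^k,2^{k+1})$.

Write $I_n=\{1,\ldots,n\}=\Iex\sqcup\Idis$ according as $f_i$ is exceptional or disintegrated. For $i\in\Iex$, fix a group $G_i$, equal to $\Gm$ or to an elliptic curve, with smooth completion $M_i$, together with an endomorphism $\alpha_i$ of $G_i$ and a finite map $\theta_i:M_i\to\bP^1$ such that $f_i\circ\theta_i=\theta_i\circ\alpha_i$. (By \cite{Mil06}, $f_i$ lifts to an affine map, and we place the origin at a fixed point of the lift.) For $i\in\Idis$, put $M_i=\bP^1$ and $\theta_i=\id$. Let $M=\prod M_i$ and $\theta=\prod\theta_i:M\to(\bP^1)^n$. For $J\subseteq I_n$ we write $M^J$, $G^J$, $(\bP^1)^J$ for the partial products and $\pi^J$ for the projections. Groups are written additively.

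\begin{definition}\label{def:special}
A subvariety of $M$ is special if, for some partition $I_n=J_0\sqcup J\sqcup J'$ with $J\subseteq\Iex$ and $J'\subseteq\Idis$, it equals
\begin{equation}\label{eq:special}
Z=\zeta\times\overline{\xi+H}\times V,
\end{equation}
where $\zeta\in M^{J_0}$, $\xi\in G^J$, $H\subseteq G^J$ is a connected algebraic subgroup, and $V\subseteq(\bP^1)^{J'}$ is irreducible and periodic. We call $(J_0,J,H,V)$ a type of $Z$. The special subvarieties of $(\bP^1)^n$ are the varieties $\theta(Z)$, and $X^{\oa}$ is defined by \eqref{eq:anomalous}. Allowing $V$ to be preperiodic gives the pre-special subvarieties and the set $X^{\oa,\pre}$.
\end{definition}

If $\Iex=\emptyset$, these are the definitions of \cite{GN}. If every $f_i$ is $x^d$, then $X^{\oa}\cap\Gm^n$ is the set of \cite{BMZ07}. Our two main theorems follow.

\begin{theorem}\label{thm:height}
Let $f_1,\ldots,f_n\in\Qbar(x)$ be arbitrary rational functions of degree at least $2$, and let $\Delta\geq1$. There is a constant $c=c(\varphi,\Delta)$ such that, for every irreducible $X\subseteq(\bP^1)^n$ of dimension $r$ and degree $\Delta$, all points $P\in X^{\oa}\cap\Per^{[r]}$ satisfy
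\begin{equation}\label{eq:main}
h_n(P)\leq c\,(1+h(X)).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:open}
With $\varphi$ and $X$ as in Theorem~\ref{thm:height}, the set $X^{\oa}$ is Zariski open in $X$. Moreover, there is a finite set $\mathcal T$ of types, depending only on $\varphi$ and $\Delta$, such that $X\setminus X^{\oa}$ is the union of the $Y\subseteq X$ that are anomalous with respect to some $\theta(Z)$ with $Z$ of type in $\mathcal T$.
\end{theorem}

\begin{remark}
The case $\Iex=\emptyset$ answers \cite[Question 7.3(a)]{GN}. The linear growth in $h(X)$ is best possible, as one sees by intersecting the lines $x_2=x_1+a$ with a fixed periodic vertical line. Unlike that of Theorem~\ref{thm:GN}, our proof does not produce explicit constants.
\end{remark}

We turn to preperiodic subvarieties. A curve in $(\bP^1)^J$ is \emph{non-trivial} if it is irreducible and no coordinate is constant on it. The \emph{slope} of a non-trivial curve $C\subset(\bP^1)^2$, with coordinates $x,y$, is $\lambda(C)=\deg(y|_C)/\deg(x|_C)$. The \emph{plane curves} of a subvariety $V\subseteq(\bP^1)^n$ are those projections $\pi^{\{i,j\}}(V)$, with $i<j$ in $\Idis$, that are non-trivial curves.

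\begin{theorem}\label{thm:pre}
Let $\varphi$ and $X$ be as in Theorem~\ref{thm:height}.
\begin{itemize}
\item[(a)] Fix an embedding $\Qbar\subset\Qbar_p$ for which the disintegrated $f_i$ have good reduction, and let $K/\Q_p$ be finite. There is $c=c(\varphi,\Delta,K)$ such that \eqref{eq:main} holds for every $K$-rational point $P\in X^{\oa,\pre}\cap\Pre^{[r]}$.
\item[(b)] Let $N\geq0$. There is $c=c(\varphi,\Delta,N)$ with the following property. Let $V$ be irreducible and preperiodic of codimension $r$, and suppose that each plane curve of $V$ with slope in $[1/c,c]$ becomes periodic after $N$ iterations. Then \eqref{eq:main} holds on $X^{\oa,\pre}\cap V$.
\end{itemize}
\end{theorem}

Since $\Q_p$ has finitely many extensions of each degree, part (a) and Northcott's theorem give the finiteness statement that a positive answer to \cite[Question 7.3(b)]{GN} would imply.

\begin{cor}
For all $\varphi$, $X$ and $D\geq 1$, the set $X^{\oa,\pre}\cap\Pre^{[r]}$ contains only finitely many points of degree at most $D$ over $\Q$.
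\end{cor}

We do not settle the preperiodic question itself. We prove neither that $X^{\oa,\pre}$ is open nor that the height is bounded on all of $X^{\oa,\pre}\cap\Pre^{[r]}$; see Remark~\ref{rem:left}.

The proofs examine a sequence of points whose heights tend to infinity, and single out the functions whose heights along it are comparatively small. As in \cite{GN}, a periodic relation of very large or very small slope makes one of its two coordinates small. We show, using Levin's theorem on symmetries of Julia sets \cite{Lev90}, that only finitely many other periodic relations exist, so that no classification is needed. For the exceptional coordinates we use Habegger's combination of the theorems of Siu and Ax \cite{Hab09a,Hab09b}. To join the two arguments, we regard each small function $v$ as an extra multiplicative coordinate and treat $dv/v$ on the same footing as the invariant forms on the groups $G_i$.

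Section~\ref{sec:periodic} describes periodic subvarieties, and Section~\ref{sec:heights} contains the height inequality. In Section~\ref{sec:anomalous} we construct anomalous subvarieties from points of large height. Theorems~\ref{thm:height}, \ref{thm:open} and \ref{thm:pre} are deduced in Sections~\ref{sec:proof height}, \ref{sec:proof open} and \ref{sec:pre}.

\section{Structure and finiteness of periodic subvarieties}\label{sec:periodic}

For $f\in\Qbar(x)$ of degree $d\geq2$, let $\hhat_f$ be the canonical height and $\mu_f$ the measure of maximal entropy on $\bP^1(\C)$. Thus $\hhat_f=h+O(1)$ and $\hhat_f\circ f=d\,\hhat_f$. The measure $\mu_f$ is the unique probability measure with continuous local potentials such that $f^*\mu_f=d\mu_f$, and its support is the Julia set.

\begin{lemma}\label{lem:slope}
Let $f,g\in\Qbar(x)$ have degree at least $2$, and let $C$ be a non-trivial $(f\times g)$-preperiodic curve.
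\begin{itemize}
\item[(a)] The maps $f$ and $g$ have the same degree $d$, and they are both exceptional or both disintegrated. For $a,b\geq0$, the curve $(f^a\times g^b)(C)$ has slope $d^{b-a}\lambda(C)$.
\item[(b)] If $f$ is disintegrated, then $\hhat_g(y)=\lambda(C)\hhat_f(x)$ for all $(x,y)\in C$.
\item[(c)] If $f$ is disintegrated and $C$ is periodic, then the normalization of $C$ is $\bP^1$, and on it $y^*\mu_g=\lambda(C)\,x^*\mu_f$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $C$ has period $m$. Then $f^m\times g^m$ induces a self-map $R$ of the normalization with $f^m\circ x=x\circ R$ and $g^m\circ y=y\circ R$. Hence $\deg f^m=\deg R=\deg g^m\geq2$, and the genus is at most $1$. In genus $1$, both $f^m$ and $g^m$ are Latt\`es maps. In genus $0$, the maps $f$, $g$, $R$ are all exceptional or all disintegrated, because this dichotomy is invariant under iteration and semiconjugacy (see \cite[Corollary 4.3]{Mil06} and \cite[Section 2.4]{Pak20}). In genus $0$, the uniqueness of canonical heights and measures also gives $\hhat_f\circ x=(\deg x)\hhat_R$ and $x^*\mu_f=(\deg x)\mu_R$, and likewise for $y$. This proves (b) and (c) for periodic $C$. The formula for the slope is immediate from the definition. The general case follows by passing to a periodic forward image of $C$, which has the same slope.
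\end{proof}

\begin{theorem}[{Ghioca--Nguyen--Ye \cite[Theorem 2.2]{GNY}}]\label{thm:GNY}
Let $n\geq3$, and let $V\subset(\bP^1)^n$ be an irreducible hypersurface that dominates every product of $n-1$ factors. If the $\varphi$-preperiodic points are Zariski dense in $V$, then every $f_i$ is exceptional.
\end{theorem}

The next statement is well known (compare \cite{MS2014,GNY}). We derive it in the form needed here.

\begin{proposition}\label{prop:shape}
Let $V\subseteq(\bP^1)^n$ be irreducible and preperiodic. There is a partition $I_n=J_0\sqcup J\sqcup J_1\sqcup\ldots\sqcup J_s$, with $J\subseteq\Iex$ and $J_1,\ldots,J_s\subseteq\Idis$, such that $V=\theta(Z)$ for
\begin{equation}\label{eq:shape}
Z=\zeta\times\overline{\xi+H}\times C_1\times\ldots\times C_s.
\end{equation}
Here $\zeta\in M^{J_0}$ lies over a preperiodic point, $\xi\in G^J$ is torsion, $H\subseteq G^J$ is a connected algebraic subgroup, and the $C_t\subseteq(\bP^1)^{J_t}$ are non-trivial preperiodic curves. If $V$ is periodic, so are the $C_t$.
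\end{proposition}

\begin{proof}
Coordinates that are constant on $V$ are preperiodic and make up $J_0$, so we may assume that there are none. By \cite[Theorem 5.1]{Fak03}, periodic points are dense in every periodic subvariety. Hence preperiodic points are dense in $V$ and in its projections.

Let $S\subseteq I_n$ be a minimal set of coordinates that are algebraically dependent on $V$. If $|S|\geq3$, then $S\subseteq\Iex$ by Theorem~\ref{thm:GNY} applied to $\pi^S(V)$. If $|S|=2$, then $S\subseteq\Iex$ or $S\subseteq\Idis$ by Lemma~\ref{lem:slope}. Let $J=\Iex$, and let $J_1,\ldots,J_s$ be the classes of $\Idis$ under pairwise algebraic dependence. It follows that each $C_t=\pi^{J_t}(V)$ is a curve and that $\dim V=\dim\pi^J(V)+s$. So $V=\pi^J(V)\times\prod C_t$.

Choose an irreducible subvariety of $M^J$ mapping onto $\pi^J(V)$. It has no constant coordinate, so it meets $G^J$, and it contains a dense set of points that are preperiodic under $\prod\alpha_i$. Those in $G^J$ are torsion. By the Manin--Mumford theorem for semiabelian varieties \cite{Hin88}, the subvariety is the closure of a torsion coset.
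\end{proof}

In particular, every special subvariety of $M$ has the form \eqref{eq:shape}, with arbitrary $\zeta$ and $\xi$ and with periodic $C_t$.

\begin{definition}
A set of non-trivial curves in $(\bP^1)^2$ is sparse if, for every $\rho\geq1$, only finitely many of its members have slope in $[1/\rho,\rho]$. A sparse family $\cF$ consists of a sparse set $\cF_{ij}$ of $(f_i\times f_j)$-preperiodic curves for each pair $i<j$ in $\Idis$.
\end{definition}

We need the following case of Levin's theorem on symmetries of Julia sets.

\begin{theorem}[Levin \cite{Lev90}]\label{thm:Levin}
Let $f$ be disintegrated, and let $U$ be a disc centered on its Julia set. There is no infinite sequence of distinct injective holomorphic maps $\tau_k:U\to\bP^1(\C)$ that converges locally uniformly to the identity and such that each $\tau_k^*\mu_f$ is a positive constant multiple of $\mu_f|_U$.
\end{theorem}

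\begin{proposition}\label{prop:sparse}
If $f$ and $g$ are disintegrated, then the set of non-trivial $(f\times g)$-periodic curves is sparse.
\end{proposition}

\begin{proof}
Fix $\rho\geq1$, an integer $q\geq2\rho+4$, and disjoint open discs $U_1,\ldots,U_q$ centered on the Julia set of $f$. Give $\bP^1(\C)$ the spherical area of total mass $1$.

Let $C$ be periodic with $\lambda(C)\leq\rho$. Regard $x,y$ as functions on its normalization $\bP^1$, and let $a=\deg x$. A component of $x^{-1}(U_i)$ of degree $m\geq2$ over $U_i$ contains at least $m-1\geq m/2$ critical points, counted with multiplicity. There are $2a-2$ critical points in all. So more than $(q-4)a\geq2\rho a$ components of $x^{-1}(\bigcup U_i)$ have degree $1$. They are disjoint and $\deg y\leq\rho a$, so one of them has image under $y$ of area at most $1/2$. Thus $C$ contains the graph of a holomorphic map $\sigma_C:U_i\to\bP^1(\C)$ whose image has area at most $1/2$. By Lemma~\ref{lem:slope}(c), $\sigma_C^*\mu_g=\lambda(C)\mu_f|_{U_i}$.

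Suppose that there are infinitely many distinct periodic curves $C_k$ with slope in $[1/\rho,\rho]$. We may assume that the maps $\sigma_k=\sigma_{C_k}$ have the same domain $U_i$ and that $\lambda(C_k)\to\lambda>0$. Each $\sigma_k$ omits three points whose mutual distances exceed an absolute constant. By Montel's theorem we may assume that $\sigma_k\to\sigma$ locally uniformly. As $\mu_g$ has continuous potentials, $\sigma^*\mu_g=\lambda\mu_f|_{U_i}\neq0$, so $\sigma$ is not constant.

The Julia set is perfect, so it has a point in $U_i$ that is not critical for $\sigma$. On a small disc about this point, the maps $\tau_k=\sigma^{-1}\circ\sigma_k$ are defined and injective for large $k$, tend to the identity, and satisfy $\tau_k^*\mu_f=(\lambda(C_k)/\lambda)\mu_f$. They are distinct, because the graph of $\sigma_k$ over any disc is Zariski dense in $C_k$. This contradicts Theorem~\ref{thm:Levin}.
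\end{proof}

\begin{remark}
Counting univalent inverse branches in this way goes back to Lyubich \cite{Lyu83}. Proposition~\ref{prop:sparse} can also be extracted from Pakovich's work on invariant curves and commuting functions \cite{Pak20,Pak23}, together with his recent bound on periods \cite{Pak26}, which rests on a theorem of Beaumont.
\end{remark}

\section{Heights along generic sequences}\label{sec:heights}

A sequence in an irreducible variety $W$ is \emph{generic} if each proper subvariety contains only finitely many of its terms. Every sequence in a variety has a subsequence that is generic in some irreducible subvariety: take a minimal closed set containing infinitely many terms.

We use two classical theorems.

\begin{theorem}[{Siu; see \cite[Theorem 2.2.15]{Laz04}}]\label{thm:Siu}
If $D,D'$ are nef $\Q$-divisors on an irreducible projective variety of dimension $m$, and $D^m>m\,D^{m-1}\cdot D'$, then $D-D'$ is big.
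\end{theorem}

\begin{theorem}[Ax \cite{Ax72}]\label{thm:Ax}
Let $H$ be a complex semiabelian variety, and let $z$ be a non-constant holomorphic map from a disc to $\Lie H$. If the image of $\exp z$ lies in no coset of a proper algebraic subgroup, then the Zariski closure of the image of $(z,\exp z)$ in $\Lie H\times H$ has dimension at least $\dim H+1$.
\end{theorem}

Let $A$ be $\Gm$ or an elliptic curve, with completion $\bar A$ and a non-zero invariant form $\omega_A$. Let $\kappa(A)\in\{1,2\}$ be the rank of the lattice of periods of $\omega_A$. Let $h_A$ be the Weil height if $A=\Gm$, and the N\'eron--Tate height of the divisor $(0)$ otherwise. Then $h_A$ is a height for a divisor of degree $1$ on $\bar A$, the function $h_A^{1/\kappa(A)}$ is subadditive, and $h_A(qP)=|q|^{\kappa(A)}h_A(P)$ for integers $q$.

On $M$ and on each $M^J$, let $h_M$ be the sum of the heights $h_{G_i}$ for $i\in\Iex$ and $h$ for $i\in\Idis$. Each of $1+h_M$ and $1+h_n\circ\theta$ is bounded by a constant times the other.

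For the rest of this section, $W$ is an irreducible projective variety of dimension $m$, $h_W$ is a height for an ample divisor $L$, and $(Q_k)$ is a generic sequence in $W$ with $t_k:=h_W(Q_k)\to\infty$. In particular $m\geq 1$, and any rational map on $W$ is defined at $Q_k$ for large $k$.

\begin{definition}
A rational $1$-form on $W_\C$ is negligible if it can be written as $\sum_i a_i\,\phi_i^*\omega_A$, with $a_i\in\R$ and finitely many rational maps $\phi_i:W\dashrightarrow A$ over $\Qbar$, in such a way that the maps $\Psi_q=\sum_i\lfloor qa_i\rfloor\phi_i$, for $q=1,2,\ldots$, satisfy
\[
\sup_{q}\ \limsup_{k\to\infty}\ \frac{h_A(\Psi_q(Q_k))}{t_k}<\infty.
\]
\end{definition}

Negligible forms are closed. If $v\in\Qbar(W)^\times$ and $h(v(Q_k))=o(t_k)$, then $dv/v$ is negligible.

\begin{lemma}\label{lem:wedge}
If $\eta_1,\ldots,\eta_m$ are negligible, then $\eta_1\wedge\ldots\wedge\eta_m=0$.
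\end{lemma}

\begin{proof}
Suppose not. Let $A_j$, $\phi_{j,i}$ and $\Psi_{j,q}$ be the data for $\eta_j$, and put $\kappa_j=\kappa(A_j)$ and $\Psi=(\Psi_{1,q},\ldots,\Psi_{m,q})$. Below, $q$ is large, and the positive constants $c_1,c_2,c_3$ do not depend on $q$.

We first bound $\deg\Psi$ from below. Choose a smooth point $w\in W(\C)$ at which all $\phi_{j,i}$ are regular maps to $A_j$ and $\bigwedge\eta_j\neq0$. The functions $z_j=\int_w\eta_j$ are coordinates near $w$. The functions $z_{j,q}=q^{-1}\int_w\Psi_{j,q}^*\omega_{A_j}$ converge to $z_j$ uniformly on a neighborhood of $w$. So $(z_{j,q})_j$ maps some neighborhood of $w$ biholomorphically onto a polydisc about $0$ that is independent of $q$. Consider the points of this neighborhood at which every $qz_{j,q}$ is a period of $\omega_{A_j}$. At each of them, $\Psi$ takes the value $\Psi(w)$ and is a local biholomorphism. Counting these points gives
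\begin{equation}\label{eq:degree}
\deg\Psi\geq c_1\,q^{\kappa_1+\ldots+\kappa_m}.
\end{equation}

Fix a smooth projective birational model $W'\to W$ on which the $\phi_{j,i}$ are morphisms to $\bar A_j$. Let $W_q\to W'$ be a further such model on which the $\Psi_{j,q}$ are morphisms too. On $W_q$, let $D_j$ and $E_{j,i}$ be the pull-backs of the class of a point under $\Psi_{j,q}$ and $\phi_{j,i}$, and keep the letter $L$ for the pull-back of $L$. All these classes are nef. We claim that
\[
c_2\,q^{\kappa_j}\sum_iE_{j,i}-D_j
\]
is pseudo-effective. If $A_j=\Gm$, then $\Psi_{j,q}$ is a monomial in the $\phi_{j,i}$ with exponents $O(q)$, and it suffices to bound its polar divisor. If $A_j$ is elliptic, then the degree of $\sum_in_i\phi_{j,i}$ on any curve is a positive semidefinite quadratic form in the $n_i$. By the Cauchy--Schwarz inequality, the displayed class is then nef.

Put $D=\sum_jq^{-\kappa_j}D_j$. The $E_{j,i}$ come from $W'$, where $L$ is big, so the claim shows that $c_3L-D$ is pseudo-effective. As $D$ and $L$ are nef, this and \eqref{eq:degree} give
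\[
D^{m-1}\cdot L\leq c_3^{m-1}L^m\qquad\text{and}\qquad D^m\geq c_1.
\]
By Theorem~\ref{thm:Siu}, $D-\epsilon L$ is big for some rational $\epsilon>0$ independent of $q$. A multiple of it is effective, so on a dense open subset of $W$ depending on $q$ we have
\[
\epsilon\,h_W\leq\sum_jq^{-\kappa_j}\,h_{A_j}\circ\Psi_{j,q}+O_q(1).
\]
Evaluate at $Q_k$, divide by $t_k$, and let $k\to\infty$. We obtain $\epsilon=O(1/q)$, which is false for large $q$.
\end{proof}

\begin{proposition}\label{prop:fibres}
Let $J\subseteq\Iex$, and let $\pi:W\to M^J$ and $u:W\to S$ be morphisms, where $S$ is projective with an ample height $h_S$. Suppose that $\pi(Q_k)\in\xi_k+H_k$, where $H_k\subseteq G^J$ is a connected algebraic subgroup of dimension $\ell$, and that
\[
h_M(\xi_k)=o(t_k),\qquad h_S(u(Q_k))=o(t_k).
\]
Then there is a connected algebraic subgroup $H\subseteq G^J$ such that the general fiber of
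\[
\Phi=(u,\ \pi\bmod H):\ \pi^{-1}(G^J)\longrightarrow S\times G^J/H
\]
has dimension at least $\max\{1,\ \dim H-\ell+1\}$.
\end{proposition}

\begin{proof}
Put $G=G^J$ and $g_k=\pi(Q_k)$. Let $A$ run over representatives of the isogeny classes of the factors of $G$. The space $\Lambda_A=\Hom(G,A)\otimes\R$ is a vector space over $\mathbb K_A=\End(A)\otimes\R\in\{\R,\C\}$; fix a norm on it. The maps $\chi\mapsto\chi^*\omega_A$ identify $\bigoplus_A\Lambda_A\otimes_{\mathbb K_A}\C$ with the space of invariant $1$-forms on $G_\C$.

Let $N_{A,k}\subseteq\Lambda_A$ be spanned by the homomorphisms that vanish on $H_k$. Since $G/H_k$ is isogenous to a product of groups $A$, we have $\sum_A\dim_{\mathbb K_A}N_{A,k}=\dim G-\ell$. After passing to a subsequence, each $N_{A,k}$ converges in a Grassmannian to a subspace $N_A$. The $N_A$ span a complex space $N$ of invariant forms, of dimension $\dim G-\ell$.

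For $g\in G$, the function $\chi\mapsto h_A(\chi(g))^{1/\kappa(A)}$ extends to a seminorm $|\cdot|_g$ on $\Lambda_A$. Expanding in a basis of $\Hom(G,A)$ gives
\[
|a|_g\ll\|a\|\,(1+h_M(g))^{1/\kappa(A)}.
\]
Let $a\in N_A$, and choose $a_k\in N_{A,k}$ tending to $a$. Since $|a_k|_{g_k}=|a_k|_{\xi_k}$ and $h_M(g_k)=O(t_k)$, we get $|a|_{g_k}=o(t_k^{1/\kappa(A)})$. If $a=\sum a^{(i)}\chi_i$ in a basis of $\Hom(G,A)$, then
\[
\Big|\sum_i\lfloor qa^{(i)}\rfloor\chi_i\Big|_{g_k}\leq q\,|a|_{g_k}+\sum_i|\chi_i|_{g_k}.
\]
So the form on $W$ obtained by pulling back $a$ is negligible. Thus $\pi^*N$ is spanned by negligible forms.

Let $v_1,\ldots,v_b$ be the pull-backs to $W$ of non-zero generators of the coordinate ring of an affine open subset of $u(W)$. The forms $dv_i/v_i$ are negligible as well. By Lemma~\ref{lem:wedge}, these forms and $\pi^*N$ span a subbundle of constant rank less than $m$ in the cotangent bundle of a smooth dense Zariski open subset of $W_\C$.

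Choose a point $w$ in that subset which lies in no proper subvariety of $W$ defined over $\Qbar$. The forms are closed, so the constant rank theorem, applied to local primitives, gives a non-constant holomorphic disc $\gamma$ through $w$ on which they all vanish. Let $Y\subseteq W_\C$ be its Zariski closure. Then $Y$ is irreducible, $\dim Y\geq1$, and $u$ is constant on $Y$.

Let $H$ be the smallest connected algebraic subgroup of $G_\C$ such that $\pi(w)+H$ contains the image of $\pi\circ\gamma$. Like every algebraic subgroup of $G_\C$, it is defined over $\Qbar$. If $H\neq0$, write $\pi\circ\gamma=\pi(w)+\exp z$ with $z$ vanishing at $w$. Then $z$ takes values in the annihilator of $N$, which has dimension $\ell$. Theorem~\ref{thm:Ax} gives
\[
\dim H+1\leq\ell+\dim Y.
\]
This also holds if $H=0$. So the fiber of $\Phi$ has the required dimension at $w$. As $\Phi$ is defined over $\Qbar$, the choice of $w$ ensures that this is the dimension of the general fiber.
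\end{proof}

\section{Construction of anomalous subvarieties}\label{sec:anomalous}

From now on we fix $r$ and $\Delta$, and put $e=n-r$. Let $B$ be the Chow variety of effective $r$-cycles of degree $\Delta$ in $(\bP^1)^n$, and let $h_B$ be the height of the Chow form. Then $B$ is projective, and
\[
\cX=\{(P,b)\in M\times B:\ \theta(P)\text{ lies in the support of }b\}
\]
is closed. If $b$ corresponds to $X$, the fiber $\cX_b$ is $\theta^{-1}(X)$.

Call an irreducible $Y\subseteq M$ \emph{$e$-anomalous} if $\dim Y\geq1$ and $Y$ lies in a special $Z$ with $\dim Z-\dim Y<e$. Using pre-special $Z$, we define \emph{$e$-pre-anomalous} in the same way. The map $Z\to\theta(Z)$ is finite and surjective. Hence the anomalous subvarieties of $X$ are exactly the images of the $e$-anomalous subvarieties contained in $\theta^{-1}(X)$, and likewise in the preperiodic case.

For $Z$ as in \eqref{eq:special}, write $Z^\circ=\zeta\times(\xi+H)\times V$.

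\begin{lemma}\label{lem:boundary}
Let $Z$ be pre-special as in \eqref{eq:special}, and let $Y\subseteq Z$ be irreducible, possibly a point. There are $J^*\subseteq J$ and $\zeta^*\in\{0,\infty\}^{J\setminus J^*}$ such that
\[
Z_1=(\zeta,\zeta^*)\times\overline{\pi^{J^*}(\xi+H)}\times V
\]
contains $Y$, and $Y$ meets $Z_1^\circ$. Moreover $\dim Z_1\leq\dim Z$.
\end{lemma}

\begin{proof}
Let $J^*$ be the set of $i\in J$ for which the $i$-th projection of $Y$ meets $G_i$. The other coordinates in $J$ are constant on $Y$, equal to $0$ or $\infty$. The general point of $\pi^{J^*}(Y)$ lies in $G^{J^*}$ and in the closure of the coset $\pi^{J^*}(\xi+H)$. This coset is closed in $G^{J^*}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $Y$ be $e$-anomalous with respect to $Z$, and let $P\in Y\cap Z^\circ$. Then $P$ lies on an irreducible curve $Y_1\subseteq Y$ that is contained in a special $Z_1$ with $\dim Z_1\leq e$ and $P\in Z_1^\circ$.
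\end{lemma}

\begin{proof}
Write $Z$ as in \eqref{eq:shape}. If $\dim Y\geq2$, choose a coordinate $x_i$ that is not constant on $Y$. Replace $Y$ by a component through $P$ of $Y\cap\{x_i=x_i(P)\}$. If $i\in J_t$, replace $C_t$ by the point $\pi^{J_t}(P)$. If $i\in J$, replace $\xi+H$ by the coset through $\pi^J(P)$ of the identity component of $\ker(H\to G_i)$. Both dimensions drop by one, and we conclude by induction.
\end{proof}

The next lemma passes from general points to all points.

\begin{lemma}\label{lem:limit}
Let $\Phi$ be as in Proposition~\ref{prop:fibres}, with general fiber of dimension at least $\delta$. Every $Q\in W$ lies on an irreducible $Y\subseteq W$ with $\dim Y\geq\delta$ such that $u$ is constant on $Y$ and
\[
\pi(Y)\subseteq\zeta^*\times\overline{\xi+\pi^{J^*}(H)}
\]
for some $J^*\subseteq J$, $\zeta^*\in M^{J\setminus J^*}$ and $\xi\in G^{J^*}$.
\end{lemma}

\begin{proof}
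Put $W^\circ=\pi^{-1}(G^J)$. Choose a smooth curve $T$, a point $t_0\in T$ and a morphism $\gamma:T\to W$ with $\gamma(t_0)=Q$ and $\gamma(T\setminus\{t_0\})\subseteq W^\circ$. Let $R$ be the closure in $T\times W$ of
\[
R^\circ=\{(t,Q'):\ t\neq t_0,\ Q'\in W^\circ,\ \Phi(Q')=\Phi(\gamma(t))\}.
\]
Every component of every fiber of $\Phi$ has dimension at least $\delta$. So the fiber of $R\to T$ has dimension at least $\delta$ at $(t,\gamma(t))$ for $t\neq t_0$. By semicontinuity, the same holds at $(t_0,Q)$. This gives an irreducible $Y\ni Q$ with $\dim Y\geq\delta$ and $\{t_0\}\times Y\subseteq R$. The identity $u(Q')=u(\gamma(t))$ holds on $R$, so $u$ is constant on $Y$.

Let $J^*$ be the set of $i\in J$ for which the $i$-th projection of $\pi(Y)$ meets $G_i$. The other coordinates of $\pi$ are constant on $Y$. Let $W^*\supseteq W^\circ$ be the open set where $\pi^{J^*}\circ\pi$ takes values in $G^{J^*}$; it meets $Y$. Let $\psi$ be the induced morphism from $W^*$ to a projective compactification of $G^{J^*}/\pi^{J^*}(H)$. The map $\psi\circ\gamma$ extends to $T$. The identity $\psi(Q')=(\psi\circ\gamma)(t)$ holds on $R^\circ$, hence on $R\cap(T\times W^*)$. Therefore $\psi$ is constant on $Y\cap W^*$.
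\end{proof}

All three theorems rest on the following statement.

\begin{proposition}\label{prop:key}
Let $(P_k,b_k)$ be a generic sequence in an irreducible $W\subseteq\cX$ with $h_M(P_k)\to\infty$. Fix a partition $I_n=J_0\sqcup J\sqcup J_1\sqcup\ldots\sqcup J_s$ with $J\subseteq\Iex$ and $J_1,\ldots,J_s\subseteq\Idis$, and assume the following.
\begin{itemize}
\item[(i)] $\pi^J(P_k)\in\xi_k+H_k$, where $H_k\subseteq G^J$ is a connected algebraic subgroup with $\dim H_k+s\leq e$.
\item[(ii)] $h_B(b_k)$, $h_M(\xi_k)$ and $h_M(\pi^{J_0}(P_k))$ are $o(h_M(P_k))$.
\item[(iii)] There is a sparse family $\cF$ such that $\pi^{\{i,j\}}(P_k)$ lies on a member of $\cF_{ij}$ whenever $i<j$ belong to the same $J_t$, $t\geq1$.
\end{itemize}
Then for every $(P,b)\in W$, the point $P$ lies on an $e$-pre-anomalous $Y\subseteq\cX_b$.

Suppose that, in place of {\rm(iii)}, each $\pi^{J_t}(P_k)$ with $t\geq 1$ lies on a non-trivial periodic curve. Then $Y$ can be taken $e$-anomalous, with respect to a special subvariety whose type lies in a finite set independent of $(P,b)$.
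\end{proposition}

\begin{proof}
By Proposition~\ref{prop:sparse}, the last hypothesis implies (iii). Take $h_W=h_M+h_B$, so that $t_k\sim h_M(P_k)$. Write $P_k=(P_{k,1},\ldots,P_{k,n})$. After passing to a subsequence, $\dim H_k=\ell$ is constant and the limits
\[
\beta_i=\lim_{k\to\infty}\hhat_{f_i}(P_{k,i})/t_k\qquad(i\in\Idis)
\]
exist. Put $J_t'=\{i\in J_t:\beta_i>0\}$ and $J_0'=J_0\cup\bigcup_{t\geq1}(J_t\setminus J_t')$.

Fix $t\geq 1$ with $J'_t\neq\emptyset$. We claim that $\Gamma_t=\pi^{J_t'}(W)$ is a preperiodic curve. No coordinate in $J_t'$ is constant on $W$, so this is clear if $|J'_t|=1$. Let $i<j$ in $J_t'$. By Lemma~\ref{lem:slope}(b), the slope of a member of $\cF_{ij}$ through $(P_{k,i},P_{k,j})$ tends to $\beta_j/\beta_i\in(0,\infty)$ as $k\to\infty$. So only finitely many members occur for large $k$, and by genericity $\pi^{\{i,j\}}(W)$ is one of them. Hence $\Gamma_t$ is a non-trivial curve whose plane curves are preperiodic. Only finitely many non-trivial curves have given plane curves, so $\Gamma_t$ is preperiodic.

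Under the last hypothesis, project the given periodic curves to $(\bP^1)^{J_t'}$. The same argument shows that only finitely many periodic curves arise in this way. By genericity $\Gamma_t$ is one of them, so it is periodic.

The projection $u:W\to M^{J_0'}\times B$ has height $o(t_k)$ along the sequence. Apply Proposition~\ref{prop:fibres} with $\pi=\pi^J$ to obtain $H$, and then apply Lemma~\ref{lem:limit}. For each $(P,b)\in W$ we get an irreducible $Y\ni P$ with $Y\times\{b\}\subseteq W$ and $\dim Y\geq\max\{1,\dim H-\ell+1\}$, which is contained in a variety
\[
Z=\zeta\times\overline{\xi+\pi^{J^*}(H)}\times\prod_{t\geq1,\ J_t'\neq\emptyset}\Gamma_t.
\]
Then
\[
\dim Z-\dim Y\leq(\dim H+s)-(\dim H-\ell+1)=\ell+s-1<e.
\]
Finally, the type of $Z$ depends only on the subset $J^*$ of $J$.
\end{proof}

\section{Proof of Theorem~\ref{thm:height}}\label{sec:proof height}

There are finitely many choices of $r$, so we keep $r$ fixed. Suppose that no constant $c$ exists. Then for each $k\geq1$ there are an irreducible $X_k$ with Chow point $b_k\in B$, an irreducible periodic $V_k$ of dimension $e$, and a point $P_k'\in X_k^{\oa}\cap V_k$ with
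\begin{equation}\label{eq:violate}
h_n(P_k')>k\,(1+h_B(b_k)).
\end{equation}

Write $V_k=\theta(Z_k)$ as in Proposition~\ref{prop:shape}, and lift $P_k'$ to $P_k\in Z_k$. Using Lemma~\ref{lem:boundary}, replace $Z_k$ by a variety of the form \eqref{eq:shape} and of dimension at most $e$ such that $P_k\in Z_k^\circ$. Its point $\xi_k$ is still torsion. The coordinates of its point $\zeta_k$ equal $0$ or $\infty$ or lie over preperiodic points. So $h_M(\xi_k)$ and $h_M(\zeta_k)$ are bounded.

By \eqref{eq:violate}, $h_M(P_k)\to\infty$ and $h_B(b_k)=o(h_M(P_k))$. Pass to a subsequence along which the partition of $I_n$ is constant and $(P_k,b_k)$ is generic in an irreducible $W\subseteq\cX$. By the periodic case of Proposition~\ref{prop:key}, $P_k$ lies on an $e$-anomalous subvariety of $\theta^{-1}(X_k)$. Hence $P_k'\notin X_k^{\oa}$, a contradiction. \qed

\section{Proof of Theorem~\ref{thm:open}}\label{sec:proof open}

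As in \cite{GN}, we study anomalous subvarieties through their points of large height. Let $U$ be the set of $(P,b)\in\cX$ such that $P$ lies on an $e$-anomalous subvariety of $\cX_b$. Let $W$ be an irreducible component of the closure $\overline U$. Since $\Qbar$ is countable, there are proper closed subsets $W_1\subseteq W_2\subseteq\ldots$ of $W$ such that every proper closed subset lies in some $W_k$. We may assume that $W_1$ contains the intersection of $W$ with the other components of $\overline U$.

Fix $k$. The set $U$ meets $W\setminus W_k$. So there are $b_k\in B$ and an $e$-anomalous $Y\subseteq\cX_{b_k}$ such that $Y\times\{b_k\}$ meets $W\setminus W_k$. Being irreducible and contained in $\overline U$, the variety $Y\times\{b_k\}$ lies in $W$.

By Lemma~\ref{lem:boundary}, $Y$ is $e$-anomalous with respect to some $Z$ such that $Y\cap Z^\circ$ is dense and open in $Y$. Apply Lemma~\ref{lem:slice} at a point $P\in Y\cap Z^\circ$ with $(P,b_k)\notin W_k$. We obtain a curve $Y_k\subseteq Y$ and a special variety
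\[
Z_k=\zeta_k\times\overline{\xi_k+H_k}\times C_{k,1}\times\ldots\times C_{k,s_k}
\]
of dimension at most $e$, such that all but finitely many $P_k\in Y_k$ satisfy $P_k\in Z_k^\circ$ and $(P_k,b_k)\in W\setminus W_k$. The height is unbounded on $Y_k$, so we may choose such a point with
\[
h_M(P_k)>k\,\big(1+h_B(b_k)+h_M(\zeta_k)+h_M(\xi_k)\big).
\]

The sequence $(P_k,b_k)$ is generic in $W$. Along a subsequence the partition of $I_n$ is constant, and the periodic case of Proposition~\ref{prop:key} applies. It shows that $W\subseteq U$, and that finitely many types account for all points of $W$.

Since $\overline U$ has finitely many components, $U$ is closed and finitely many types account for all of $U$. These types depend only on $\varphi$, $r$ and $\Delta$. Let $\mathcal T$ be their union over all $r$. If $b$ is the Chow point of $X$, then $X\setminus X^{\oa}=\theta(U_b)$, where $U_b$ is the fiber of $U$. This set is closed because $\theta$ is finite. \qed

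\section{Preperiodic subvarieties}\label{sec:pre}

\subsection{Preperiodic curves over a $p$-adic field}
Let $K/\Q_p$ be finite, with ring of integers $\mathcal O$ and maximal ideal $\fm$. The next lemma is the local form of the cancellation theorem of Bell, Matsuzawa and Satriano \cite{BMS23}, and we follow their proof.

\begin{lemma}\label{lem:cancel}
Let $g\in K(x)$ have degree at least $2$ and good reduction. There is $N_0$ such that, if $a,b\in\bP^1(K)$ and $g^N(a)=g^N(b)$ for some $N$, then $g^{N_0}(a)=g^{N_0}(b)$.
\end{lemma}

\begin{proof}
We may replace $g$ by an iterate, and $a,b$ by their images under a fixed iterate. There are finitely many residue classes, so we may assume that $a$ and $b$ lie in one class, which $g$ maps into itself. In a suitable coordinate this class is $\fm$ and $g\in\mathcal O[[z]]$. If $g'(0)$ is a unit, then $g$ is injective on $\fm$.

Otherwise $g$ is a contraction of $\fm$. Move its fixed point to $0$. Then $g(\fm^j)\subseteq\fm^{j+1}$, so we may assume that $a,b\in\fm^j$ for any fixed $j$. Write $g(z)=cz^\nu\varepsilon(z)$ with $c\neq0$ and $\varepsilon(0)=1$. If $\nu=1$, then $g$ is injective near $0$. If $\nu\geq2$, the B\"ottcher coordinate
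\[
v(z)=z\prod_{i\geq0}\varepsilon(g^i(z))^{\nu^{-i-1}}
\]
is a power series over $K$ that converges and is injective near $0$, and $v\circ g=c\,v^\nu$. So $v(a)=\omega v(b)$ for some $\omega\in K$ with $\omega^{\nu^N}=1$. As $K$ has finitely many roots of unity, $\omega^{\nu^{N_0}}=1$ for some $N_0$ independent of $a$ and $b$.
\end{proof}

The next lemma is a local form of a case of Zhong's theorem on preimages \cite{Zho25}.

\begin{lemma}\label{lem:preimage}
Let $g$ be as in Lemma~\ref{lem:cancel}, let $f\in K(x)$ be non-constant, and let $C$ be a non-trivial curve over $K$ with $(f\times g)(C)=C$. There is $N_0$ such that every $K$-point whose orbit meets $C$ is mapped into $C$ by $(f\times g)^{N_0}$.
\end{lemma}

\begin{proof}
Put $C_m=(\id\times g^m)(C)$. Then $(f\times\id)(C_{m+1})=C_m$. The degree of the first coordinate on $C_m$ is non-increasing in $m$, so it is constant for $m\geq m_0$. For such $m$, the curves $C_{m+1}\subseteq(f\times\id)^{-1}(C_m)$ are finite over the first factor and of the same degree. Hence they are equal.

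Suppose that $(f^N(a),g^N(b))\in C$. Then $(f^N(a),g^{N+m_0}(b))\in C_{m_0}$, and therefore $(a,g^{N+m_0}(b))\in C_{N+m_0}$. So there is $b'$ with $(a,b')\in C$ and $g^{N+m_0}(b')=g^{N+m_0}(b)$. The degree of $b'$ over $K$ is bounded in terms of $C$, so $b'$ is rational over a fixed finite extension of $K$. Lemma~\ref{lem:cancel} over that extension gives $g^{N_0}(b')=g^{N_0}(b)$. Thus $(f\times g)^{N_0}(a,b)=(f\times g)^{N_0}(a,b')\in C$.
\end{proof}

\begin{proposition}\label{prop:p-adic sparse}
Let $f,g\in\Qbar(x)$ be disintegrated, with good reduction for a fixed embedding $\Qbar\subset\Qbar_p$. There is a sparse set of $(f\times g)$-preperiodic curves whose union contains every $K$-point of every non-trivial preperiodic curve.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:slope} we may assume $\deg f=\deg g=d$. Let $\Sigma$ be the union of the non-trivial periodic curves with slope in $[1,d]$. By Proposition~\ref{prop:sparse} there are finitely many of them, and $f\times g$ permutes them. Enlarge $K$ so that $f$, $g$ and these curves are defined over it. Lemma~\ref{lem:preimage}, applied to an iterate, gives $N_0$ such that $(f\times g)^{N_0}$ maps into $\Sigma$ every $K$-point whose orbit meets $\Sigma$.

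Consider the irreducible components of the curves
\[
\Sigma_{a,b}=(f^{a+N_0}\times g^{b+N_0})^{-1}(\Sigma),\qquad a,b\geq0,\quad ab=0.
\]
They are non-trivial, and they are preperiodic because $f\times g$ maps $\Sigma_{a,b}$ into itself. The slopes of the components of $\Sigma_{a,b}$ lie in $[d^{a-b},d^{a-b+1}]$, so together they form a sparse set.

Given a non-trivial preperiodic curve $C$, choose $a,b$ as above with $d^{b-a}\lambda(C)\in[1,d]$. Some forward image of $(f^a\times g^b)(C)$ then lies in $\Sigma$. Hence the $K$-points of $C$ lie on $\Sigma_{a,b}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pre}}
Suppose that (a) or (b) fails for $c=k$, for every $k\geq1$. As in Section~\ref{sec:proof height}, we get preperiodic varieties $V_k$, points $P_k'\in X_k^{\oa,\pre}\cap V_k$ satisfying \eqref{eq:violate}, and lifts $P_k$. Along a subsequence, these satisfy hypotheses (i) and (ii) of Proposition~\ref{prop:key}. If $i<j$ lie in the same block $J_t$ with $t\geq1$, then $\pi^{\{i,j\}}(P_k)=\pi^{\{i,j\}}(P'_k)$ lies on a plane curve of $V_k$. It remains to verify (iii).

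In case (a), this point is $K$-rational, and Proposition~\ref{prop:p-adic sparse} provides $\cF$.

In case (b), let $\cF$ consist of the plane curves of all the $V_k$. Fix $\rho\geq1$. A member with slope in $[1/\rho,\rho]$ either comes from one of the finitely many $V_k$ with $k<\rho$, or is mapped by the $N$-th iterate onto a periodic curve of the same slope. By Proposition~\ref{prop:sparse} there are finitely many such members, so $\cF$ is sparse.

In both cases Proposition~\ref{prop:key} gives $P_k'\notin X_k^{\oa,\pre}$, a contradiction. \qed

\begin{remark}\label{rem:left}
By Theorem~\ref{thm:pre}(b), what is left of the height question in \cite[Question 7.3(b)]{GN} concerns relations of bounded slope that take arbitrarily long to become periodic, such as $f^N(x_1)=f^N(x_2)$ with $N\to\infty$. The components of these curves do not form a sparse set, and our method says nothing about their points of unbounded local degree. The same difficulty arises for curves in \cite{Ngu15} and for one-parameter families in \cite{DGKNTY}.
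\end{remark}

\begin{thebibliography}{99}

\bibitem{Ax72} J.~Ax, \emph{Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups}, Amer. J. Math. \textbf{94} (1972), 1195--1204.

\bibitem{BMS23} J.~P.~Bell, Y.~Matsuzawa and M.~Satriano, \emph{On dynamical cancellation}, Int. Math. Res. Not. (2023); arXiv:2106.11544.

\bibitem{BMZ07} E.~Bombieri, D.~Masser and U.~Zannier, \emph{Anomalous subvarieties---structure theorems and applications}, Int. Math. Res. Not. (2007), rnm057.

\bibitem{DGKNTY} L.~DeMarco, D.~Ghioca, H.~Krieger, K.~D.~Nguyen, T.~J.~Tucker and H.~Ye, \emph{Bounded height in families of dynamical systems}, arXiv:1703.05365.

\bibitem{Fak03} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem{Ge} T.~Ge, \emph{Intersecting subvarieties of abelian schemes with group subschemes I}, arXiv:2411.16108.

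\bibitem{GN} D.~Ghioca and K.~D.~Nguyen, \emph{Dynamical anomalous subvarieties: structure and bounded height theorems}, Adv. Math. \textbf{288} (2016), 1433--1462; numbering as in arXiv:1408.5455.

\bibitem{GNY} D.~Ghioca, K.~D.~Nguyen and H.~Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for endomorphisms of $(\bP^1)^n$}, Compos. Math. \textbf{154} (2018), 1441--1472.

\bibitem{Hab09a} P.~Habegger, \emph{On the bounded height conjecture}, Int. Math. Res. Not. (2009), 860--886.

\bibitem{Hab09b} P.~Habegger, \emph{Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension}, Invent. Math. \textbf{176} (2009), 405--447.

\bibitem{Hab12} P.~Habegger, \emph{Effective height upper bounds on algebraic tori}, arXiv preprint (2012).

\bibitem{Hin88} M.~Hindry, \emph{Autour d'une conjecture de Serge Lang}, Invent. Math. \textbf{94} (1988), 575--603.

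\bibitem{Kuh20} L.~K\"uhne, \emph{The bounded height conjecture for semiabelian varieties}, Compos. Math. \textbf{156} (2020), 1405--1456.

\bibitem{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Lev90} G.~M.~Levin, \emph{Symmetries on Julia sets}, Math. Notes \textbf{48} (1990), 1126--1131.

\bibitem{Lyu83} M.~Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 351--385.

\bibitem{MS2014} A.~Medvedev and T.~Scanlon, \emph{Invariant varieties for polynomial dynamical systems}, Ann. of Math. \textbf{179} (2014), 81--177.

\bibitem{Mil06} J.~Milnor, \emph{On Latt\`es maps}, in: Dynamics on the Riemann sphere, Eur. Math. Soc., 2006, 9--43.

\bibitem{Ngu15} K.~D.~Nguyen, \emph{Some arithmetic dynamics of diagonally split polynomial maps}, Int. Math. Res. Not. (2015); arXiv:1304.3052.

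\bibitem{Pak20} F.~Pakovich, \emph{Finiteness theorems for commuting and semiconjugate rational functions}, arXiv:1604.04771.

\bibitem{Pak23} F.~Pakovich, \emph{Invariant curves for endomorphisms of $\bP^1\times\bP^1$}, Math. Ann. \textbf{385} (2023); arXiv:1904.10952.

\bibitem{Pak26} F.~Pakovich, \emph{Bounds on periods of curves for split rational maps}, arXiv:2611.29437.

\bibitem{Zho25} X.~Zhong, \emph{Preimages question for surjective endomorphisms on $(\bP^1)^n$}, New York J. Math. \textbf{31} (2025), 633--649.

\end{thebibliography}
\end{document}
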